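\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\CI}{\langle\mathcal{CI}\rangle}
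\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\sfl}{sf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Hermitian forms and the relative Novikov conjecture]
{Hermitian forms over $\ell^1$ group algebras and the relative Novikov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the relative Novikov conjecture for every homomorphism $G\to\Gamma$ between groups that coarsely embed into Hilbert space. More generally, $G$ may be an extension of such groups or a direct limit of such extensions, and $\Gamma$ may be any group whose maximal Baum--Connes assembly map is rationally injective. The main step shows that, after inverting $2$, the signature of every nonsingular hermitian form over $\C G$ lies in the image of the maximal assembly map. We also give a counterexample to the maximal strong relative Novikov conjecture.
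\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The higher signatures of a closed oriented manifold pair its $L$-class with the cohomology of its fundamental group. The Novikov conjecture predicts that they depend only on the oriented homotopy type. For a manifold $M$ with boundary, one uses instead the relative cohomology of the homomorphism $\pi_1\partial M\to\pi_1M$. The corresponding prediction, for homotopy equivalences of pairs, is the relative Novikov conjecture. In this paper we prove it whenever the groups involved coarsely embed into Hilbert space, with no condition on the homomorphism.

All groups below are countable, and \emph{coarsely embeddable} always refers to Hilbert space. Let $h\colon G\to\Gamma$ be a homomorphism. Deng, Tian, Xie and Yu \cite{DTXY} obtain the relative Novikov conjecture when $\Gamma$ is coarsely embeddable and $\ker(h)$ is hyperbolic or a-T-menable. They study the relative assembly map
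\[
\mu^{G,\Gamma}_{max}\colon K_*^{G,\Gamma}(\underline EG,\underline E\Gamma)\to K_*(C^*_{max}(G,\Gamma))
\]
and a reduced variant. Their injectivity theorems assume the \emph{good kernel property}: the Baum--Connes conjecture with coefficients holds for all subgroups of $G$ that contain $\ker(h)$ with finite index. Earlier results are due to Deeley--Goffeng \cite{DG} and Kubota \cite{Kub}. Later, Tian, Xie and Yu \cite{TXY} proved injectivity for all pairs of coarsely embeddable groups, with a different target algebra $C^*_\gamma(G,\Gamma)$ built from a $\gamma$-element. Their main theorem does not assert that relative higher signatures are homotopy invariant.

The difficulty is already visible in the five lemma. To deduce relative injectivity from absolute injectivity, one needs \emph{surjectivity} of
\[
\mu^G_{max}\colon K^G_*(\underline EG)\to K_*(C^*_{max}(G)).
\]
As pointed out in \cite{TXY}, property (T) obstructs this. Our first result shows that the relative map itself can fail to be injective. Thus the maximal strong relative Novikov conjecture of \cite{DTXY} is false, and the good kernel property cannot be dropped from their Theorem A.

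\begin{thmx}\label{A}
There are a torsion-free hyperbolic group $G$ and a surjection $h\colon G\to\Gamma=\Z^3$ such that the kernel of $\mu^{G,\Gamma}_{max}$ contains an element of infinite order.
\end{thmx}

The relative Novikov conjecture, however, involves only those $K$-theory classes that come from hermitian forms over the group ring. We show that these classes do lie in the image of assembly, for the following groups.

\begin{defn}
A \emph{coarsely embeddable series} for $G$ is a chain $1=N_0\subseteq\dots\subseteq N_r=G$ of normal subgroups of $G$ such that each $N_i/N_{i-1}$ is coarsely embeddable. Let $\mathfrak E$ be the class of direct limits of sequences of groups that have such a series. The connecting homomorphisms need not be injective.
\end{defn}

\begin{eg}\label{ex}\leavevmode
\begin{enumerate}
\item $\mathfrak E$ contains all coarsely embeddable groups. These include all hyperbolic, a-T-menable and exact groups, and all linear groups \cite{GHW}.
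\item If $\ker(h)$ and $\Gamma$ are coarsely embeddable, then $G\in\mathfrak E$. Such a group need not be coarsely embeddable \cite{AT}.
\end{enumerate}
\end{eg}

Our tool is a Witt group $W(B)$ of hermitian forms over a Banach $*$-algebra $B$, with $2$ inverted. The main analytic result holds for every group.

\begin{thmx}\label{B}
Let $G$ act on a nonempty compact metrizable space $Y$, and let $X=\Prob(Y)$ be the space of probability measures on $Y$. Then the inclusion of the constant functions induces an injection
\[
W(\ell^1(G))\to W(\ell^1(G,C(X))).
\]
\end{thmx}

For an invertible self-adjoint matrix $a$ over a unital $C^*$-algebra, let $\sig(a)=[1_{(0,\infty)}(a)]-[1_{(-\infty,0)}(a)]$ be its signature in $K_0$. Theorem \ref{B} and a theorem of Tu \cite{Tu} give the required substitute for surjectivity.

\begin{thmx}\label{C}
Let $G\in\mathfrak E$, and let $a$ be a self-adjoint invertible element of $M_n(\C G)$. Then $2^m\sig(a)\in K_0(C^*_{max}(G))$ lies in the image of $\mu^G_{max}$ for some $m\ge0$.
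\end{thmx}

From this we deduce our main theorem. It allows the boundary to be disconnected.

\begin{thmx}\label{D}
Let $h_i\colon G_i\to\Gamma$, $1\le i\le l$, be arbitrary homomorphisms. Assume that each $G_i$ belongs to $\mathfrak E$ and that $\mu^\Gamma_{max}$ is rationally injective. Then the relative higher signatures of compact oriented smooth manifolds over $(B\Gamma,\bigsqcup_iBG_i)$ are invariant under orientation-preserving homotopy equivalences of pairs. In particular, this holds if
\begin{enumerate}
\item $\Gamma$ and all $G_i$ are coarsely embeddable, or
\item $\Gamma$ and all $\ker(h_i)$ are coarsely embeddable.
\end{enumerate}
If the $G_i\in\mathfrak E$ are torsion-free, the assumption on $\Gamma$ can be weakened to rational injectivity of $K_*(B\Gamma)\to K_*(C^*_{max}(\Gamma))$.
\end{thmx}

Case (1) is the topological counterpart of the main theorem of \cite{TXY}, and case (2) contains the theorem of \cite{DTXY} on relative higher signatures. The general statement also allows $\Gamma$ to be any group that coarsely embeds into a Banach space with property (H) \cite{KY}. For arbitrary groups the relative conjecture contains the Novikov conjecture, and we do not prove it in that generality.

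To prove Theorem \ref{B}, we let functions on $X$ act by Toeplitz-type operators on closed differential forms on $X$. A path of hermitian forms then has a spectral flow in each degree $j$, which up to sign is independent of $j$. In degree $0$ it is the class we want to detect. In a high degree it vanishes, because of Hadamard's determinant inequality.

Several ideas are borrowed. The use of $\Prob(Y)$ is due to Higson \cite{Hig}. Transfers over contractible $G$-spaces come from work on the Farrell--Jones conjecture, and the tensor squares of Section \ref{squares} are modelled on the multiplicative hyperbolic forms of Bartels--L\"uck \cite{BL}. Trading exact equivariance for compactness goes back to Higson--Kasparov \cite{HK}. The use of Banach space representations to get past property (T) is due to Lafforgue \cite{Laf}.

Section \ref{witt} sets up the Witt groups, and Section \ref{forms} contains the estimates on differential forms. Theorems \ref{A}, \ref{B} and \ref{C} are proved in Section \ref{proofs}, and Theorem \ref{D} in Section \ref{app}.

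\section{Witt groups of Banach $*$-algebras}\label{witt}

In this section we collect the formal properties of hermitian forms that we need. The functor $W$ is a variant of Karoubi's topological Witt group \cite{Kar}.

\subsection{Definition and basic properties}
Let $B$ be a complex Banach algebra with a continuous involution, and let $B^+$ be its unitization. A \emph{form over $B$} is an invertible self-adjoint element of some $M_{2n}(B^+)$ whose scalar part has signature zero. Put $e=\operatorname{diag}(1,-1)$ and $e_n=e^{\oplus n}$. Every scalar form of size $2n$ is homotopic to $e_n$.

Let $H(B)$ be the set of forms modulo homotopy and the relation $a\sim a\oplus e$. It is an abelian group under block sum. The inverse of $[a]$ is $[-a^{-1}]$, by the homotopy
\[
\begin{pmatrix}a\cos t&\sin t\\ \sin t&-a^{-1}\cos t\end{pmatrix},\qquad 0\le t\le\pi/2 .
\]
If $B$ is unital, then $B^+\cong B\oplus\C$. In that case we discard the scalar part and work with invertible self-adjoint elements of $M_{2n}(B)$.

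\begin{defn}
$W(B)$ is the quotient of $H(B)[\frac12]$ by the relations $[-a]=-[a]$.
\end{defn}

Equivalently, $W(B)$ is the $(-1)$-eigenspace of the involution $[a]\mapsto[-a]$ on $H(B)[\frac12]$. So it is a natural direct summand of $H(B)[\frac12]$. For $C^*$-algebras, $\sig$ defines a natural homomorphism $W(B)\to K_0(B)[\frac12]$.

\begin{lem}\label{basic}\leavevmode
\begin{enumerate}
\item $W$ is homotopy invariant and half exact.
\item If $B$ is the closure of a directed union of closed $*$-subalgebras $B_i$, then $W(B)=\varinjlim W(B_i)$.
\item The corner embedding $B\to M_m(B)$ induces an isomorphism on $W$.
\item If $a=u^*a_0u$, with $a_0$ a scalar form and $u$ invertible, then $[a]=0$ in $W(B)$.
\item Suppose that $B$ has a closed ideal $I$ such that $II^*=I^*I=0$ and $I+I^*$ is dense. Then $W(B)=W(C_0(\R,B))=0$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to prove (1)--(3) for $H$.

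(1) Homotopy invariance is clear. If two forms $a,a'$ are close, then $u=(a^{-1}a')^{1/2}$, defined by the binomial series, satisfies $u^*=aua^{-1}$. Hence $u^*au=a'$. It follows that homotopic forms are congruent by an element of the identity component of the general linear group.

Now let $J$ be a closed $*$-ideal, and let the class of $a$ vanish in $H(B/J)$. After stabilization, the image of $a$ is congruent to $e_n$ by an element of the identity component. Lift this element to an element $u$ of the identity component over $B^+$. Then $u^*au$ is a form over $J$, and it is homotopic to $a$.

(2) Approximate a form and its inverse by matrices over some $B_i^+$, the first of them self-adjoint. The first is then invertible over $B_i^+$ by a Neumann series. Treat homotopies in the same way, using piecewise linear approximations.

(3) The inclusion $M_m(B)^+\subseteq M_m(B^+)$ induces a left inverse. It is also a right inverse, as one sees by conjugating with a unitary path from the identity to the flip of $\C^m\otimes\C^m$.

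(4) Since $a_0$ is homotopic to $-a_0$, we have $[a]=[-a]=-[a]$.

(5) By density, every form is homotopic to a form $a=a_0+x+x^*$, with $a_0$ scalar and $x$ a matrix over $I$. Then
\[
a=(a_0+x)a_0^{-1}(a_0+x^*)=(a_0+x^*)a_0^{-1}(a_0+x).
\]
So $a_0+x$ is invertible, and (4) applies. The algebra $C_0(\R,B)$ satisfies the same hypothesis as $B$.
\end{proof}

\subsection{Spectral flow}\label{flow}
Let $J$ be a closed $*$-ideal of a Banach $*$-algebra $R$. Consider the mapping cone
\[
C(R,J)=\{(\xi,c)\in C_0((0,1],R/J)\oplus R:\ \xi(1)=c+J\}.
\]
Half exactness and homotopy invariance have the usual formal consequences \cite[Section 21.4]{Bla}. The inclusion $J\to C(R,J)$ induces an isomorphism on $W$, the functor $W$ is split exact, and the sequence
\begin{equation}\label{les}
W(C_0(\R,R/J))\to W(J)\to W(R)\to W(R/J)
\end{equation}
is exact. The proofs apply to Banach algebras because surjections of Banach spaces have continuous sections.

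Let $R$ be unital. Call a path $(c_t)_{t\in[0,1]}$ of self-adjoint elements of $M_{2n}(R)$ \emph{admissible} if $c_0=e_n$, $c_1$ is invertible, and each $c_t$ is invertible modulo $J$. Such a path defines a form over $C(R,J)$ with scalar part $e_n$, hence a class
\[
\sfl(c)\in W(J).
\]
This class is natural in $(R,J)$ and invariant under homotopies of admissible paths. It vanishes if all $c_t$ are invertible, since it then comes from the contractible algebra $C_0((0,1],R)$. If $J=R$, then $\sfl(c)=[c_1]$.

\subsection{Tensor squares}\label{squares}
Fix a group $G$. Let $E$ be a real normed space, $L(E)$ its algebra of bounded operators, and $\cD\subseteq L(E)$ a unital subalgebra. Tensor products in this subsection are over $\R$. Give $\cD\otimes\cD^{\op}$ the norm
\begin{equation}\label{norm}
\Big\|\sum S_i\otimes T_i\Big\|=\sup_{U\in L(E),\ \|U\|\le1}\max\Big\{\Big\|\sum S_iUT_i\Big\|,\ \Big\|\sum T_iUS_i\Big\|\Big\}.
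\end{equation}
It is submultiplicative, and $\|S\otimes T\|\le\|S\|\|T\|$.

Let $\cR(\cD)$ be the completion of $\cD\otimes\cD^{\op}\otimes\C G$ in the norm $\|\sum\xi_\beta\otimes\beta\|=\sum\|\xi_\beta\|$, where $\beta$ runs over the real basis $\{g,ig\}$ of $\C G$. For matrices we use the same formula, with $\beta$ running over the products of $g$ and $ig$ with the matrix units. These real norms are submultiplicative and equivalent to complex norms. The involution
\[
(S\otimes T\otimes b)^*=T\otimes S\otimes b^*
\]
makes $\cR(\cD)$ a Banach $*$-algebra. It is a closed subalgebra of $\cR(L(E))$.

Let $\cF$ be the ideal of finite rank operators in $\cD$. Define closed $*$-ideals of $\cR(\cD)$ by
\[
\cK(\cD)=\overline{\cF\otimes\cF\otimes\C G},\qquad
\cJ(\cD)=\overline{(\cF\otimes\cD+\cD\otimes\cF)\otimes\C G}.
\]
A \emph{morphism} $\cD\to\cD'$ is a unital homomorphism that sends $\cF$ into $\cF'$ and whose tensor square is bounded for \eqref{norm}. A \emph{module} is a left $\cD$-module, with no topology, on which the elements of $\cF$ act with finite rank.

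\begin{lem}\label{modules}
Every module $Z$ determines a homomorphism $s_Z\colon W(\cJ(\cD))\to W(\ell^1(G))$ with the following properties.
\begin{enumerate}
\item $s_Z=s_{Z'}+s_{Z''}$ for every exact sequence $0\to Z'\to Z\to Z''\to0$ of modules.
\item $s_Z$ is compatible with restriction of modules along morphisms.
\item For $E=\cD=Z=\R$, the map $s_Z$ is the identity.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Lemma \ref{basic}(5) to $\cJ(\cD)/\cK(\cD)$, taking for $I$ the closure of the image of $\cF\otimes\cD\otimes\C G$. By \eqref{les} we get $W(\cJ(\cD))\cong W(\cK(\cD))$. Finitely many finite rank operators generate a finite-dimensional algebra. So Lemma \ref{basic}(2) gives
\[
W(\cJ(\cD))=\varinjlim_{\cE}W(\cE\otimes\cE^{\op}\otimes\ell^1(G)),
\]
where $\cE$ runs over the finite-dimensional subalgebras of $\cF$.

First let $Z$ be a finite-dimensional $\cE$-module. Let $S\otimes T$ act on $\End(Z)$ by $U\mapsto SUT$. Its adjoint for the nondegenerate symmetric form $\tr(UV)$ is $T\otimes S$. Choose a basis of $\End(Z)$, with Gram matrix $\sigma$. A form $a$ over $\cE\otimes\cE^{\op}\otimes\ell^1(G)$ acts as an invertible matrix $a_Z$ over $\ell^1(G)^+$, and $(1\otimes\sigma)a_Z$ is a form. Its class defines $s_Z[a]$.

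Suppose that $Z=Z'\oplus Z''$. Then $\End(Z)$ is the orthogonal sum of $\End(Z')$, $\End(Z'')$ and $\Hom(Z',Z'')\oplus\Hom(Z'',Z')$. The two $\Hom$ spaces are invariant and isotropic. They contribute a form $\left(\begin{smallmatrix}0&c\\c^*&0\end{smallmatrix}\right)$, whose class vanishes by Lemma \ref{basic}(4). Hence $s_Z=s_{Z'}+s_{Z''}$. A general extension is a block triangular representation of $\cE$. Scaling the off-diagonal block deforms it to the direct sum, so (1) holds in finite dimensions.

For a general module $Z$, use any finite-dimensional subspace $Z_0\supseteq\cE Z$. Modules with zero action contribute zero. By additivity, $s_{Z_0}$ is therefore independent of $Z_0$ and compatible with enlarging $\cE$. This defines $s_Z$. Property (1) follows by considering $Z_0\cap Z'$, $Z_0$ and the image of $Z_0$ in $Z''$. Properties (2) and (3) hold by construction.
\end{proof}

\section{Differential forms on spaces of measures}\label{forms}

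In this section $Y$ is a nonempty, compact, metrizable and totally disconnected $G$-space, and $X=\Prob(Y)$. We construct norms and a contraction for the de Rham complex of $X$. Both depend on an integer $k\ge2$, which is usually omitted from the notation. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $k\to\infty$, with all functions and group elements fixed.

\subsection{Norms}
Let $\cL$ be the space of locally constant real functions on $Y$. Integration turns them into affine functions on $X$. They generate a dense subalgebra $\cP$ of $C(X,\R)$.

A finite clopen partition of $Y$ gives an affine surjection from $X$ onto a simplex. Let $\Omega^j$ be the space of all pullbacks of smooth real $j$-forms under such surjections, and let $(\Omega,d)$ be the resulting complex. We regard $\omega\in\Omega^j$ as a function $\omega(x;v_1,\dots,v_j)$, where $x\in X$ and the $v_i$ are signed measures of total mass zero. Wedge products follow the determinant convention.

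Functions $f\in\cP$ act on $\Omega$ by multiplication, and $g\in G$ acts by $u_g=(g^{-1})^*$. Thus the algebraic crossed product $\cS=\cP\rtimes G$ acts on $\Omega$. For $\varphi\in\cL$ put $\alpha_\varphi\omega=d\varphi\wedge\omega$.

Fix a proper length function $|\cdot|$ on $G$. Let $\chi_1,\chi_2,\dots$ list the characteristic functions of the clopen subsets of $Y$, and set
\[
\varrho_k(y,y')=\sup_{i,g}\ \exp\big(-(i+|g|)/k^2\big)\,|\chi_i(gy)-\chi_i(gy')| .
\]
This is an ultrametric of diameter at most $1$, and its closed balls of positive radius are clopen. Each $g\in G$ has Lipschitz constant at most $\exp(|g|/k^2)$. The level sets of a function $\varphi\in\cL$ involve only finitely many $\chi_i$, so
\begin{equation}\label{lip}
\limsup_{k\to\infty}\Lip(\varphi)\le2\|\varphi\|_\infty .
\end{equation}
Define
\begin{align*}
\|v\|&=\sup\{|v(\varphi)|:\ \varphi\in\cL,\ \Lip(\varphi)\le1\},\\
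\|\omega\|&=\sup\{|\omega(x;v_1,\dots,v_j)|:\ x\in X,\ \|v_i\|\le1\}.
\end{align*}
Then $\|x-x'\|\le1$ for $x,x'\in X$. Multiplication by $f$ has norm at most $\|f\|_\infty$, and
\begin{equation}\label{group}
\|u_g\|\le\exp(2|g|/k)\quad\text{on }\Omega^j\text{ for }j\le2k .
\end{equation}

\begin{lem}\label{hadamard}
On $\Omega^j$ we have
$\displaystyle\|\alpha_{\varphi_1}\cdots\alpha_{\varphi_n}\|\le\binom{j+n}{n}\,n^{n/2}\prod_{i=1}^n\Lip(\varphi_i)$.
\end{lem}

\begin{proof}
Evaluate $d\varphi_1\wedge\dots\wedge d\varphi_n\wedge\omega$ on $j+n$ vectors of norm at most one. The result is a sum over the $n$-element subsets $I$ of these vectors. Each term is $\pm\det(v(\varphi_i))_{i\le n,\,v\in I}$ times the value of $\omega$ on the remaining vectors. By Hadamard's inequality, the determinant has absolute value at most $n^{n/2}\prod\Lip(\varphi_i)$.
\end{proof}

For a homogeneous operator $S$ on $\Omega$ put $\delta S=dS-(-1)^{\deg S}Sd$. Then $\delta$ is a graded derivation and $\delta^2=0$. For $f\in\cP$, the operator $\delta(fu_g)=df\wedge u_g$ is a finite sum of operators $\alpha_\varphi f'u_g$ with $\varphi\in\cL$ and $f'\in\cP$. So for each $S\in\cS$ there is a constant $C_S$, independent of $k$, with
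\begin{equation}\label{deltaS}
\|S\|\le C_S,\qquad\|\delta S\|\le C_S(j+1)\qquad\text{on }\Omega^j\text{ for }j\le2k .
\end{equation}

\subsection{A contraction}

\begin{lem}\label{contraction}
There is an operator $\theta$ of degree $-1$ on $\Omega$, depending on $k$, with the following properties.
\begin{enumerate}
\item $\delta\theta=1-p$, where $p$ is bounded of rank one on $\Omega^0$ and zero in positive degrees.
\item $\|\theta\|\le1/j+2/k^2$ on $\Omega^j$ for $j\ge1$.
\item For each $\varphi\in\cL$, $\|\theta\alpha_\varphi+\alpha_\varphi\theta\|=O(1/k)$ on $\Omega^j$, uniformly for $k/2\le j\le2k$.
\item $\theta=\theta'+\theta''$, where $\theta''$ has finite rank, and $\|\theta'\|\le3/k^2$ and $\|\delta\theta'\|\le3$ in every degree.
\end{enumerate}
\end{lem}

\begin{proof}
We use the homotopy formula for a segment $\gamma_s=(1-s)\gamma_0+s\gamma_1$ of affine maps with linear parts $\gamma_s'$. It says that $\delta$ takes the operator
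\begin{equation}\label{homotopy}
\omega\longmapsto\int_0^1\omega(\gamma_sx;\ \gamma_1x-\gamma_0x,\ \gamma_s'v_2,\dots,\gamma_s'v_j)\,ds
\end{equation}
to $\gamma_1^*-\gamma_0^*$. The affine maps below descend to the simplex of every sufficiently fine partition. Hence all operators preserve $\Omega$, and only the finite-dimensional formula is needed.

Fix $x_0\in X$. Let $\theta_0$ be the operator \eqref{homotopy} for $\gamma_0\equiv x_0$ and $\gamma_1=\mathrm{id}$. Then $\delta\theta_0=1-p_0$, where $p_0$ evaluates functions at $x_0$. On $\Omega^j$ we have $\|\theta_0\|\le\int_0^1s^{j-1}ds=1/j$. For $\omega\in\Omega^j$ with $j\ge1$, the value of $(\theta_0\alpha_\varphi+\alpha_\varphi\theta_0)\omega$ at $x$ is
\[
\int_0^1s^j\,(\varphi(x)-\varphi(x_0))\,\omega(\gamma_sx)\,ds
+\int_0^1(s^{j-1}-s^j)\,d\varphi\wedge\iota_{x-x_0}\omega(\gamma_sx)\,ds .
\]
Therefore
\begin{equation}\label{anti}
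\|\theta_0\alpha_\varphi+\alpha_\varphi\theta_0\|\le2\Lip(\varphi)/(j+1)\quad\text{on }\Omega^j .
\end{equation}

Put $\eta=k^{-2}$. The closed $\eta$-balls form a finite partition of $Y$. Let $q\colon Y\to Y$ collapse each of them to one of its points. Since $\varrho_k$ is an ultrametric, $q$ is $1$-Lipschitz. It moves points by at most $\eta$. Let $\Delta=\Prob(q(Y))\subseteq X$, and choose a smooth probability density $\nu$ with compact support in the interior of this simplex. For $w\in\Delta$ put
\[
\gamma^w(x)=(1-\eta)q_*x+\eta w .
\]
The linear part of $\gamma^w$ has norm at most $1$, and $\|\gamma^wx-x\|\le2\eta$.

Let $Q$ be the $\nu$-average of the operators $(\gamma^w)^*$. Let $\theta_1$ be the $\nu$-average of the operators \eqref{homotopy} for $\gamma_0=\gamma^w$ and $\gamma_1=\mathrm{id}$. Then
\[
\delta Q=0,\qquad\|Q\|\le1,\qquad\delta\theta_1=1-Q,\qquad\|\theta_1\|\le2\eta .
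\]
Define $\theta=\theta_1+\theta_0Q$. Then (1) holds with $p=p_0Q$, and (2) is clear.

Given $\varphi\in\cL$, we have $\varphi\circ q=\varphi$ for large $k$, so $Q\alpha_\varphi=(1-\eta)\alpha_\varphi Q$. Thus
\[
\theta\alpha_\varphi+\alpha_\varphi\theta=(\theta_1\alpha_\varphi+\alpha_\varphi\theta_1)+(\theta_0\alpha_\varphi+\alpha_\varphi\theta_0)Q-\eta\,\theta_0\alpha_\varphi Q .
\]
Now (3) follows from \eqref{anti} and $\|\alpha_\varphi\|=O(k)$.

For (4), fix $k$. We claim that there is a finite rank operator $F$ of degree zero with $\|Q-F\|\le\eta$ and $\|\delta F\|\le\eta$. If $\Delta$ is a point, take $F=Q$. Otherwise, $Q$ restricts a form to $\Delta$, applies an integral operator, and pulls the result back by $q_*$. In affine coordinates, the integral operator acts on the coefficients of $j$-forms by the kernel $(1-\eta)^j\kappa$, where
\[
\kappa(x,z)=\eta^{-\dim\Delta}\,\nu\big((z-(1-\eta)x)/\eta\big).
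\]
This kernel is smooth, and it vanishes for $z$ outside a compact subset of the interior of $\Delta$. Approximate $\kappa$ in the $C^1$ norm by a finite sum $\sum b_i(x)c_i(z)$ of products of smooth functions, with the $c_i$ compactly supported in the interior. Let $F$ be the resulting operator. The kernels of $d(Q-F)$ and, after integration by parts, of $(Q-F)d$ consist of first derivatives of the error. So $Q-F$ and $\delta F=-\delta(Q-F)$ can be made arbitrarily small. This proves the claim.

Put $\theta''=\theta_0F$ and $\theta'=\theta_1+\theta_0(Q-F)$. Then $\|\theta'\|\le3\eta$, and
\[
\delta\theta'=(1-Q)+(1-p_0)(Q-F)+\theta_0\,\delta F
\]
has norm at most $2+3\eta\le3$.
\end{proof}

The next estimate is the key to Theorem \ref{B}. A \emph{word} is a formal product of letters $f\in\cP$, letters $u_g$, and \emph{special letters} $\theta\alpha_\varphi$ with $\varphi\in\cL$. For every $k$ it defines an operator on $\Omega^k$.

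\begin{prop}\label{words}
Let $S$ be a word with function letters $f_1,\dots,f_r$ and special letters $\theta\alpha_{\varphi_1},\dots,\theta\alpha_{\varphi_n}$. Then
\[
\limsup_{k\to\infty}\big\|S|_{\Omega^k}\big\|\le\frac{4^n}{\sqrt{n!}}\prod_{i=1}^r\|f_i\|_\infty\prod_{i=1}^n\|\varphi_i\|_\infty .
\]
\end{prop}

\begin{proof}
Move all the operators $\alpha_\varphi$ to the right end of the word. They commute with functions, and $\alpha_\varphi u_g=u_g\alpha_{\varphi\circ g}$. Moving one of them past $\theta$ changes the sign and creates an error term. That term contains an anticommutator as in Lemma \ref{contraction}(3), together with $n-1$ factors $\theta$ and $n-1$ factors $\alpha$. All degrees that occur lie between $k-n$ and $k+n$, where $\|\theta\|\le(1+o(1))/k$ and $\|\alpha\|=O(k)$. So each error term is $O(1/k)$. The number of error terms does not depend on $k$.

By \eqref{lip}, \eqref{group} and Lemma \ref{hadamard}, the remaining term has norm at most
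\[
k^{-n}\binom{k+n}{n}n^{n/2}\prod_i\|f_i\|_\infty\prod_i\big(2\|\varphi_i\|_\infty\big)+o(1).
\]
Finally, $k^{-n}\binom{k+n}{n}\to1/n!$ and $n^{n/2}\le2^n\sqrt{n!}$.
\end{proof}

\subsection{Toeplitz operators}
Let $E=\Omega^0\oplus\dots\oplus\Omega^k$, with the maximum norm. Let $\cC\subseteq L(E)$ be the algebra of degree-preserving operators that commute with $d\colon\Omega^j\to\Omega^{j+1}$ for all $j<k$.

Let $S$ be an operator of degree zero on $\Omega$ such that $S$ and $\delta S$ are bounded in each degree. Put
\[
\tau(S)=S-\theta\,\delta S=\delta(\theta S)+pS,\qquad
\tau'(S)=\delta(\theta'S)=(\delta\theta')S-\theta'\,\delta S .
\]
Both are chain maps, since $\delta(pS)=p\,\delta S=0$ for degree reasons. So they restrict to elements of $\cC$. Their difference $pS+\delta(\theta''S)$ has finite rank. Also $\tau(u_g)=u_g$.

\begin{lem}\label{toeplitz}
For $S,S'\in\cS$ the following hold on $E$.
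\begin{enumerate}
\item $\|\tau(S)\|=O(1)$, and $\tau(S)-S$ is the sum of a bounded finite rank operator and an operator of norm $O(1/k)$, both of degree zero.
\item $\tau'(S)=(\delta\theta')S+O(1/k)$.
\item $\tau(S)\tau(S')-\tau(SS')$ is the sum of a finite rank element of $\cC$ and an element of $\cC$ of norm $O(1/k)$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (1) and (2) follow from \eqref{deltaS} and Lemma \ref{contraction}(2),(4). For (3), put $T=S\theta'\,\delta S'$. Since $\tau(S')$ is a chain map,
\[
\tau(S)\tau(S')=\tau(S\tau(S'))=\tau(SS')-\tau(T)-\tau(S\theta''\,\delta S').
\]
The last term has finite rank, and so does $\tau(T)-\tau'(T)$. We have $\|T\|=O(1/k)$, and $\delta T=(\delta S)\theta'\,\delta S'+S(\delta\theta')\,\delta S'$ has norm $O(k)$. Hence
\[
\|\tau'(T)\|\le3\|T\|+3k^{-2}\|\delta T\|=O(1/k).\qedhere
\]
\end{proof}

\section{The proofs of the main results}\label{proofs}

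In this section we prove Theorems \ref{B}, \ref{C} and \ref{A}, in this order.

\subsection{Injectivity for Witt groups}
We may assume in Theorem \ref{B} that $Y$ is totally disconnected. Indeed, choose a continuous surjection $c$ from the Cantor set $K$ onto $Y$. The shift-invariant compact space
\[
Y'=\{(z_g)\in K^G:\ c(z_g)=g^{-1}c(z_1)\text{ for all }g\}
\]
maps equivariantly onto $Y$, and the theorem for $Y'$ implies the theorem for $Y$. We can therefore use the notation of Section \ref{forms}.

For $f\in\cP$ let $\widetilde f\in\cP\otimes\cP$ be the symmetric function $\widetilde f(x,x')=f\big(\frac{x+x'}2\big)$. Since $G$ acts affinely on $X$, the formulas
\[
\pi(f)=\widetilde f\otimes1,\qquad\pi(g)=u_g\otimes u_{g^{-1}}\otimes g
\]
define a unital $*$-homomorphism $\pi\colon\cS\otimes\C\to\cS\otimes\cS^{\op}\otimes\C G$. Through the action of $\cS$ on $E$, we also regard its values as elements of $\cR(L(E))$. Put
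\[
\Phi=(\tau\otimes\tau\otimes\mathrm{id})\circ\pi\colon\ \cS\otimes\C\to\cR(\cC).
\]
This linear map preserves the involution and agrees with $\pi$ on $\C G$. We extend $\pi$ and $\Phi$ to matrices.

As in Section \ref{squares}, we norm a matrix $r=\sum r_\beta\beta$ over $\ell^1(G,C(X))$, with $r_\beta\in C(X,\R)$, by $\|r\|=\sum\|r_\beta\|_\infty$. If $\widetilde f=\sum f_i\otimes f_i'$, then for $U\in L(E)$, $\omega\in E$ and $x\in X$,
\[
\Big(\sum f_iUf_i'\omega\Big)(x)=\big(U(\widetilde f(x,\cdot)\,\omega)\big)(x).
\]
So the norm \eqref{norm} of $\widetilde f$ is at most $\|f\|_\infty$. By \eqref{group}, matrices $r$ over $\cS\otimes\C$ supported in a fixed finite subset of $G$ satisfy
\begin{equation}\label{sup}
\|\pi(r)\|\le(1+o(1))\,\|r\| .
\end{equation}

\begin{proof}[Proof of Theorem \ref{B}]
Recall that $W$ is a natural direct summand of $H[\frac12]$. It is therefore enough to prove the following. If a form $a\in M_{2N}(\ell^1(G))$ is homotopic to $e_N$ over $\ell^1(G,C(X))$, then $[a]=0$ in $W(\ell^1(G))$.

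The algebra $\cS\otimes\C$ is dense in $\ell^1(G,C(X))$. Approximate the homotopy by a piecewise linear path of self-adjoint matrices $a_t$ over $\cS\otimes\C$, invertible over $\ell^1(G,C(X))$. We arrange that $a_0=e_N$ and that $a_1\in M_{2N}(\C G)$ is a form over $\ell^1(G)$ with $[a_1]=[a]$. Next approximate $a_t^{-1}$ by a piecewise linear path of matrices $b_t$ over $\cS\otimes\C$, with $b_1\in M_{2N}(\C G)$, so that
\[
r_t=1-b_ta_t\quad\text{satisfies}\quad\|r_t\|\le1/100 .
\]
These paths do not depend on $k$, and they lie in a bounded subset of a finite-dimensional space. Hence all estimates below are uniform in $t$. We use repeatedly that a self-adjoint element with a left inverse is invertible.

Put $c_t=\Phi(a_t)$. For $j\le k$, restriction to $\Omega^j$ is a morphism $\cC\to L(\Omega^j)$. It is contractive for \eqref{norm}, because an operator $U$ on $\Omega^j$ extends by zero to $E$. Let $c^j_t$ be the image of $c_t$ over $\cR(L(\Omega^j))$. We now choose $k$ so large that Steps 1--3 hold.

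\smallskip
\emph{Step 1. For large $k$, the path $c$ is admissible for $(\cR(\cC),\cJ(\cC))$.}

We have $c_0=e_N$. Also $\pi(b_1)c_1=1-\pi(r_1)$ over $\cR(\cC)$, so $c_1$ is invertible by \eqref{sup}. By Lemma \ref{toeplitz}(1),(3), modulo $\cJ(\cC)$,
\[
\Phi(b_t)c_t\equiv1-\Phi(r_t)+O(1/k)\equiv1-(\tau'\otimes\tau'\otimes\mathrm{id})\pi(r_t)+O(1/k).
\]
By Lemma \ref{toeplitz}(2),
\[
(\tau'\otimes\tau'\otimes\mathrm{id})\pi(r_t)=(\delta\theta'\otimes1\otimes1)\,\pi(r_t)\,(1\otimes\delta\theta'\otimes1)+O(1/k).
\]
This has norm at most $9/100+o(1)$. So $c_t$ is invertible modulo $\cJ(\cC)$.

\smallskip
\emph{Step 2. For large $k$ and all $j\le k$, we have $\sfl(c^j)=0$ in $W(\cJ(L(\Omega^j)))$.}

Work over $\cR(L(\Omega^j))$. By \eqref{sup}, the elements $\pi(a_t)$ are invertible, with inverses bounded uniformly in $t$, $j$ and large $k$. By Lemma \ref{toeplitz}(1), $c^j_t-\pi(a_t)$ is $O(1/k)$ modulo $\cJ(L(\Omega^j))$. This difference vanishes for $t=0,1$. So the linear homotopy from $c^j$ to the path $\pi(a_t)$ consists of admissible paths. A path of invertibles has zero spectral flow.

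\smallskip
\emph{Step 3. For large $k$, every $c^k_t$ is invertible over $\cR(L(\Omega^k))$.}

Over this algebra, write
\[
\pi(b_t)c^k_t=1-(A_0+A_1),\qquad A_0=\pi(r_t),\qquad A_1=\pi(b_t)\big(\pi(a_t)-c^k_t\big).
\]
For $S\in\cS$, the operator $S-\tau(S)=\theta\,\delta S$ is a finite sum of words with one special letter each. Hence $A_0$ and $A_1$ are linear combinations, with bounded coefficients, of finitely many tensors $S\otimes T\otimes\beta$. Here $S$ and $T$ are words, $\beta$ is a basis element, and the list of tensors is independent of $k$ and $t$. Every tensor used for $A_1$ contains a special letter.

We have $\limsup_k\|A_0\|\le1/100$ by \eqref{sup}. By Proposition \ref{words}, $\limsup_k\|A_1\|\le C_0$ for some $C_0\ge1$. Choose $\varepsilon>0$ with $(100C_0)^\varepsilon\le25$. Expand $(A_0+A_1)^m$ into $2^m$ products, and let $\Pi$ be one of them, with $n$ factors $A_1$. If $n\le\varepsilon m$, then
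\[
\limsup_{k\to\infty}\|\Pi\|\le100^{-m}(100C_0)^n\le4^{-m}.
\]
If $n>\varepsilon m$, expand $\Pi$ into tensors $S\otimes T\otimes\beta$. Their number and their coefficients grow at most exponentially in $m$. The words have length $O(m)$ in a fixed finite alphabet. In each tensor, $S$ or $T$ contains at least $\varepsilon m/2$ special letters. So Proposition \ref{words} gives
\[
\limsup_{k\to\infty}\|\Pi\|\le\frac{C^m}{\sqrt{\lceil\varepsilon m/2\rceil!}},
\]
with $C$ independent of $m$. Fix $m$ so large that this bound is at most $4^{-m}$. Then $\limsup_k\sup_t\|(A_0+A_1)^m\|\le2^{-m}<1$. Thus $1-(A_0+A_1)$ is invertible for large $k$, and so is $c^k_t$.

\smallskip
\emph{Step 4. Conclusion.}

Fix $k$, and put $z=\sfl(c)\in W(\cJ(\cC))$. Let $Z^j\subseteq\Omega^j$ be the space of closed forms. Then $Z^0=\R$, and $Z^{j+1}=d\Omega^j$ by Lemma \ref{contraction}(1). So we have exact sequences of $\cC$-modules
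\[
0\to Z^j\to\Omega^j\to Z^{j+1}\to0,\qquad0\le j<k .
\]
By Step 2 and Lemma \ref{modules},
\begin{equation}\label{alternate}
s_{Z^j}(z)+s_{Z^{j+1}}(z)=s_{\Omega^j}(z)=0 .
\end{equation}

Let $\cD\subseteq L(\Omega^k)$ be the algebra of operators that preserve $Z^k$. The path $c^k$ lies over the closed subalgebra $\cR(\cD)$ of $\cR(L(\Omega^k))$. By Step 3, the set of $t$ for which $c^k_t$ is invertible over $\cR(\cD)$ is closed. It is also open and contains $0$, so it equals $[0,1]$. Thus the image of $z$ in $W(\cJ(\cD))$ is zero. Since $Z^k$ is a $\cD$-module, $s_{Z^k}(z)=0$. Now \eqref{alternate} gives $s_{Z^0}(z)=0$.

Finally, the action on $Z^0=\R$ is a morphism $\cC\to\R$; to check boundedness, take $U=1$ in \eqref{norm}. It sends each $u_g$ to $1$, so it sends $c_1=\pi(a_1)$ to $a_1$. Since $\cJ(\R)=\cR(\R)=\ell^1(G)$, Section \ref{flow} and Lemma \ref{modules}(2),(3) give $s_{Z^0}(z)=[a_1]$. Hence $[a]=[a_1]=0$.
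\end{proof}

\subsection{Signatures and the assembly map}
Let $KK^G$ be the Kasparov category of separable $G$-$C^*$-algebras. Let $\CI_G$ be the localizing subcategory generated by the algebras induced from finite subgroups. A morphism is a \emph{weak equivalence} if its restriction to every finite subgroup is invertible. We use three known results.
\begin{enumerate}
\item[(K1)] Every split exact, stable, homotopy invariant functor from separable $G$-$C^*$-algebras to an additive category factors uniquely through $KK^G$ \cite{Tho,Mey}. Stability means that $A\otimes\mathbb K(H)\to A\otimes\mathbb K(H\oplus H')$ induces an isomorphism for all nonzero separable $G$-Hilbert spaces $H$ and $H'$.
\item[(K2)] There are $P_G\in\CI_G$ and a weak equivalence $D_G\colon P_G\to\C$, and the induced map $K_*(P_G\rtimes_{max}G)\to K_*(C^*_{max}(G))$ identifies with $\mu^G_{max}$. A weak equivalence between objects of $\CI_G$ is invertible. The categories $\CI$ are preserved by induction from subgroups and by tensor product with any algebra \cite{MN}.
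\item[(K3)] If $G$ is coarsely embeddable, there is a nonempty compact metrizable $G$-space $Y$ such that the groupoid $\Prob(Y)\rtimes G$ is a-T-menable \cite{STY}; see also \cite[Section 4.2]{DTXY}. By Tu's theorem \cite{Tu}, in the form of \cite[Section 8]{MN}, the morphism $D_G\otimes\mathrm{id}_{C(\Prob(Y))}$ is then invertible in $KK^{\Prob(Y)\rtimes G}$.
\end{enumerate}

\begin{lem}\label{descent}
The functor $F(A)=W(\ell^1(G,A))$ factors through $KK^G$. The maps $\sig\colon F(A)\to K_0(A\rtimes_{max}G)[\frac12]$ are natural on $KK^G$.
\end{lem}

\begin{proof}
Split exactness and homotopy invariance were shown in Section \ref{witt}. Let $U$ be a unitary representation of $G$ on $H$. The map $\sum a_gg\mapsto\sum a_g(1\otimes U_g)g$ is an isometric $*$-isomorphism from $\ell^1(G,A\otimes\mathbb K(H))$ to the corresponding algebra for the trivial action on $H$. It is compatible with inclusions of representations. So stability follows from Lemma \ref{basic}(2),(3). Now apply (K1) to the functor that sends $A$ to the arrow $\sig$, in the additive category of homomorphisms of abelian groups.
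\end{proof}

The next lemma is a standard permanence argument. Compare Deng's proof of the Novikov conjecture for extensions of coarsely embeddable groups \cite{Deng}.

\begin{lem}\label{series}
Suppose that $G$ has a coarsely embeddable series. Then there is a nonempty compact metrizable $G$-space $Y$ such that $C(X')\in\CI_G$ for every compact metrizable $G$-space $X'$ with a continuous $G$-map to $\Prob(Y)$.
\end{lem}

\begin{proof}
We use induction on the length $r$ of the series. Let $\Lambda=G/N_{r-1}$, and let $Y_\Lambda$ be given by (K3). If $X'$ maps to $\Prob(Y_\Lambda)$, then pulling back along $X'\rtimes G\to\Prob(Y_\Lambda)\rtimes\Lambda$ gives
\begin{equation}\label{inflate}
C(X')\cong P_\Lambda\otimes C(X')\quad\text{in }KK^G .
\end{equation}
For $r=1$ this proves the lemma.

Let $r>1$. For a finite subgroup $L\subseteq\Lambda$, let $G_L$ be its preimage in $G$. Coarse embeddability passes to finite index overgroups. So $N_0\subseteq\dots\subseteq N_{r-2}\subseteq G_L$ is a coarsely embeddable series of length $r-1$. Let $Y_L$ be the $G_L$-space given by induction, and put
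\[
Y=Y_\Lambda\times\prod_L\operatorname{Map}_{G_L}(G,Y_L).
\]
This is a countable product, so $Y$ is a compact metrizable $G$-space. It maps $G_L$-equivariantly to $Y_L$.

Suppose that $X'$ maps to $\Prob(Y)$. Then $C(X')\in\CI_{G_L}$ for every $L$. For every separable $L$-$C^*$-algebra $A$, (K2) now gives
\[
(\Ind_L^\Lambda A)\otimes C(X')\cong\Ind_{G_L}^G(A\otimes C(X'))\in\CI_G .
\]
The objects $A'\in KK^\Lambda$ with $A'\otimes C(X')\in\CI_G$ form a localizing subcategory. It therefore contains $P_\Lambda$, and \eqref{inflate} finishes the proof.
\end{proof}

\begin{prop}\label{dirac}
If $G$ has a coarsely embeddable series, then $\mu^G_{max}$ is injective, and $F(D_G)\colon F(P_G)\to W(\ell^1(G))$ is an isomorphism.
\end{prop}

\begin{proof}
Take $Y$ from Lemma \ref{series}, put $X=\Prob(Y)$, and let $u\colon\C\to C(X)$ be the unit. A finite subgroup of $G$ fixes a point of $X$, and the linear contraction to this point is equivariant. So $u$ is a weak equivalence. By (K2), $u\circ D_G$ is invertible, and hence $\mu^G_{max}$ is injective. Moreover $F(u)F(D_G)$ is an isomorphism, and $F(u)$ is injective by Theorem \ref{B}. Therefore $F(D_G)$ is an isomorphism.
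\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose first that $G$ has a coarsely embeddable series. By Proposition \ref{dirac}, $[a\oplus a]=F(D_G)y$ for some $y\in F(P_G)$. By Lemma \ref{descent},
\[
2\sig(a)=(D_G)_*\sig(y)\quad\text{in }K_0(C^*_{max}(G))[\tfrac12].
\]
The theorem follows from (K2).

In general, $G=\varinjlim G_i$ for groups $G_i$ with such series. Since $\C G=\varinjlim\C G_i$, the matrix $a$ is the image of a self-adjoint invertible matrix over some $\C G_i$. The maximal assembly map is natural for all group homomorphisms \cite{MV,BEL}, so the result follows from the first case.
\end{proof}

\subsection{A counterexample for the maximal relative assembly map}

\begin{proof}[Proof of Theorem \ref{A}]
By Ollivier--Wise \cite{OW}, there is an exact sequence
\[
1\to N\to G\xrightarrow{\,h\,}\Gamma=\Z^3\to1
\]
in which $N$ has property (T) and $G$ has a finite graphical $\frac16$ presentation. Such a group is torsion-free, hyperbolic, and of cohomological dimension at most two \cite{Oll,OW}.

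Let $p\in C^*_{max}(G)$ be the image of the Kazhdan projection of $N$. In each unitary representation of $G$, it is the projection onto the $N$-invariant vectors. Hence $p$ is central, $pn=p$ for $n\in N$, and $h(p)=1$. So $h(g)\mapsto pg$ defines a $*$-homomorphism $C^*_{max}(\Gamma)\to C^*_{max}(G)$ that is a right inverse to $h$. It follows that $h$ is surjective on $K$-theory. By exactness, the map $K_*(C^*_{max}(\Gamma))\to K_*(C^*_{max}(G,\Gamma))$ is zero.

Both groups are torsion-free, so the domain of the relative assembly map is $K_*(B\Gamma,BG)$. Consider the fundamental class of the torus $B\Gamma$ in $K_1(B\Gamma)$. Its Chern character has a nonzero component in degree $3$, while $H_3(BG;\Q)=0$. So no nonzero multiple of this class comes from $K_1(BG)$, and its image $\xi\in K_1(B\Gamma,BG)$ has infinite order. The assembly maps commute with the long exact sequences. Thus $\mu^{G,\Gamma}_{max}(\xi)$ lies in the image of the zero map above.
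\end{proof}

\section{Applications to the relative Novikov conjecture}\label{app}

In this section we deduce Theorem \ref{D} from Theorem \ref{C}. Write $BG=\bigsqcup_iBG_i$, and regard it as a subspace of $B\Gamma$ by means of a mapping cylinder. Put
\[
\cH_n(\,\cdot\,)=\bigoplus_{j\ge0}H_{n-4j}(\,\cdot\,;\Q).
\]
A compact oriented smooth $n$-manifold $N$ with a map $\psi\colon(N,\partial N)\to(B\Gamma,BG)$ has the class
\[
\lambda(N,\psi)=\psi_*\big(L(N)\cap[N,\partial N]\big)\in\cH_n(B\Gamma,BG).
\]
The \emph{relative higher signatures} are the pairings of this class with $H^*(B\Gamma,BG;\Q)$. So we must prove that $\lambda(M,\psi f)=\lambda(N,\psi)$ for every orientation-preserving homotopy equivalence of pairs $f\colon(M,\partial M)\to(N,\partial N)$.

From now on all $K$-groups and symmetric $L$-groups are tensored with $\Q$. For a group $\Lambda$, let $\iota\colon K_*(B\Lambda)\to K^\Lambda_*(\underline E\Lambda)$ be the canonical map. We use the following standard facts.
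\begin{enumerate}
\item[(S1)] The $L$-theory assembly maps $A$ form a map from the exact $\cH_*$-sequence of $(B\Gamma,BG)$ to the exact sequence
\[
\bigoplus_iL^n(\Z G_i)\to L^n(\Z\Gamma)\to L^n(\Z\Gamma,\Z G)\to\bigoplus_iL^{n-1}(\Z G_i).
\]
They send $\lambda(N,\psi)$ to the symmetric signature, which is invariant under orientation-preserving homotopy equivalences of pairs \cite{Ran1,Ran2}.
\item[(S2)] For $4\mid n$, the group $L^n(\C\Lambda)$ is generated by invertible self-adjoint matrices, and their signatures define a natural map $\sig\colon L^n(\Z\Lambda)\to K_0(C^*_{max}(\Lambda))$. If $V$ is a closed oriented $n$-manifold with signature operator $D_V$ and a map $\psi\colon V\to B\Lambda$, then
\[
\sig A(\lambda(V,\psi))=\mu^\Lambda_{max}\,\iota(\psi_*[D_V]).
\]
The components of the Chern character of $\psi_*[D_V]$ are those of $\lambda(V,\psi)$, multiplied by powers of $2$. If $\mu^\Lambda_{max}\circ\iota$ is injective, then $A\colon\cH_*(B\Lambda)\to L^*(\Z\Lambda)$ is injective. These results are due to Mishchenko and Kasparov; see \cite{Kas,HR}.
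\item[(S3)] The map $\iota$ has a left inverse $\rho$ that is natural for all group homomorphisms. Indeed, equivariant $K$-homology has induction maps along arbitrary homomorphisms, compatible with composition \cite{BEL}. Take the induction map $K^\Lambda_*(\underline E\Lambda)\to K_*(\underline E\Lambda/\Lambda)$ along $\Lambda\to1$, and use that $B\Lambda\to\underline E\Lambda/\Lambda$ is a rational homology isomorphism.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{D}]
Replace the manifolds by their products with a torus $T^j$, and all groups by their products with $\Z^j$. This multiplies the classes $\lambda$ by $[T^j]$. It preserves the class $\mathfrak E$. It also preserves the hypothesis on $\Gamma$, since the assembly map for $\Gamma\times\Z$ is the sum of two shifted copies of the one for $\Gamma$. So we may assume that $4\mid n$.

Put $\xi=\lambda(M,\psi f)-\lambda(N,\psi)$. By (S1), $A(\xi)=0$. The map $A$ is injective for a group with a coarsely embeddable series, by Proposition \ref{dirac} and (S2). Group homology and $L$-groups commute with direct limits, so $A$ is injective for each $G_i$. Hence the boundary of $\xi$ in $\cH_{n-1}(BG)$ vanishes, and $\xi$ is the image of some $y\in\cH_n(B\Gamma)$. By exactness,
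\[
A(y)=\sum_ih_{i*}x_i\qquad\text{for some }x_i\in L^n(\Z G_i).
\]

By Theorem \ref{C}, $\sig(x_i)=\mu^{G_i}_{max}(z_i)$ for some $z_i\in K^{G_i}_0(\underline EG_i)$. By Thom's theorem, $y=t\,\lambda(V,\psi')$ for some $t\in\Q$ and some closed oriented $n$-manifold $V$ with a map $\psi'\colon V\to B\Gamma$. Put $y'=t\,\psi'_*[D_V]$. Then (S2) and naturality give
\[
\mu^\Gamma_{max}(\iota y')=\sig A(y)=\sum_ih_{i*}\sig(x_i)=\mu^\Gamma_{max}\Big(\sum_ih_{i*}z_i\Big).
\]
The hypothesis on $\Gamma$ yields $\iota y'=\sum_ih_{i*}z_i$. If the $G_i$ are torsion-free, then each $z_i$ lies in the image of $\iota$, so injectivity of $\mu^\Gamma_{max}\circ\iota$ is enough for this step.

Applying $\rho$, we obtain $y'=\sum_ih_{i*}\rho(z_i)$. So the Chern character of $y'$ lies in the image of $H_*(BG;\Q)\to H_*(B\Gamma;\Q)$. This image is a graded subspace, so by (S2) it contains every component of $y$. Therefore $\xi=0$.

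In cases (1) and (2) of the theorem, $G_i\in\mathfrak E$ by Example \ref{ex}, and $\mu^\Gamma_{max}$ is injective by \cite{Yu,STY}.
\end{proof}

\end{document}
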